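# Negative mass and the failure of the Aubin–Schoen inequality for GJMS operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge2$ we construct a closed, locally conformally flat manifold of dimension $2k+1$ whose GJMS operator of order $2k$ is coercive and has a positive Green function, but whose mass is negative everywhere. Its $Q$-curvature Yamabe constant equals that of the round sphere and is not attained. For $k\ge4$ it has positive scalar curvature. For $k=3$ and positive scalar curvature, we prove the positive mass theorem in the locally conformally flat case and disprove it in general.

## 1. Introduction

Let $(M,g)$ be a closed connected manifold of dimension $n>2k$. Let $P$ be its GJMS operator of order $2k$ [GJMS], multiplied by the positive constant for which $P|z|^{2k-n}=\delta_0$ on $\mathbb R^n$. Put
$$Y_k(M)=\inf_{0\ne u\in H^k(M)}\frac{\langle u,Pu\rangle}{\|u\|_{2n/(n-2k)}^2}.$$
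The condition $Y_1>0$ says that $[g]$ contains a metric of positive scalar curvature. The usual hypothesis in the constant $Q$-curvature problem is

**(P)** $P$ is positive definite (written $P>0$), and its Green function $G$ is positive.

We abbreviate "locally conformally flat" to lcf. In a flat conformal chart, $G(z,z')-|z-z'|^{2k-n}$ is smooth. Its value on the diagonal is the *mass* $m$, whose sign is conformally invariant.

For $k=1$, the positive mass theorem [SY, BW] gives $m>0$ unless $M$ is conformal to $S^n$. It is the key to the Aubin–Schoen inequality $Y_1(M)<Y_1(S^n)$, and hence to the existence of minimizers [S]. This inequality says that, for $k=1$, the sharp Sobolev inequality
$$\|u\|_{2n/(n-2k)}^2\le Y_k(S^n)^{-1}\langle u,Pu\rangle+B\|u\|_2^2\tag{1.1}$$
holds with $B=0$ only on the round conformal sphere. Carletti and Robert [CR] studied the analogue of (1.1) for $\Delta^k$ and proposed (1.1) for further study.

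### Previous results

For $k=2$, the positive mass theorem holds under (P) and $Y_1>0$. This is due to Humbert–Raulot, Gursky–Malchiodi, Hang–Yang and Avalos–Laurain–Lira [HR, GM, HY, ALL]. Gong, Kim and Wei ask whether $Y_1>0$ can be removed [GKW1, Remark 1.2].

For $k\ge3$, positivity of the mass is known for spherical space forms [Mi], for Kleinian manifolds of small Poincaré exponent [QR], and along deformations of the round sphere [GKW2]. The general question, raised for example in [Lu], has remained open. Positive mass is a hypothesis in the existence theorem of Mazumdar–Vétois [MV] and in the compactness theorems [MP, GKW1, GKW2]. The topological existence argument of [MN] was designed to avoid it. The example in [GLW] shows that curvature positivity need not imply (P), but it does not address the mass.

### New results

**Theorem A.** For every $k\ge2$ there is a closed lcf manifold $X$ of dimension $n=2k+1$ satisfying (P) such that:

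1. The mass is negative at every point.
2. $Y_k(X)=Y_k(S^n)$, and the infimum is not attained. In particular, (1.1) holds with $B=0$.
3. If $k\ge4$, then $Y_1(X)>0$.

**Theorem B.** For $k=3$ there is a closed $7$-manifold satisfying (P) and $Y_1>0$ whose mass is negative on a nonempty conformally flat open set.

**Theorem C.** Let $k=3$ and $n\ge7$. If $M$ is lcf, $Y_1(M)>0$ and $P>0$, then the mass is positive everywhere, unless $M$ is conformal to the round sphere.

Together with the known results, these theorems determine the orders for which the positive mass theorem holds as a statement about all dimensions $n>2k$.

| Hypotheses | True for | False for |
|---|---|---|
| (P) | $k=1$ | every $k\ge2$ |
| (P), $Y_1>0$ | $k\le2$ | every $k\ge3$ |
| (P), $Y_1>0$, lcf | $k\le3$ | every $k\ge4$ |

Our counterexamples have dimension $2k+1$. We make no claim about counterexamples in other dimensions.

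### Method

The $L^2$ Green function of $\mathbb{RP}^{2k-3}\times\mathbb H^4$ is explicit, is positive, and has negative mass (§3). Because the symbol of $P$ has a double root, $P$ remains coercive on suitable twisted arithmetic quotients (§4). The Green functions of these quotients are positive only up to a small error. We repair this by attaching many small handles, whose combined effect is to add a small constant to the Green function (§5). Sections 6, 7 and 8 prove Theorems A, B and C.

## 2. Conventions and tools

We take $\Delta\ge0$. Until §8, $k\ge2$ and $n=2k+1$. Put $p=2n/(2n-1)$, so that $1<p<2$ and $p'=2n$.

The operator $P$ maps densities $u$ of weight $-\frac12$ to densities $f$ of weight $\frac12-n$, which we call *sources*. The quantities $\|u\|_{2n}$, $\|f\|:=\|f\|_p$ and $\langle f,u\rangle$ are conformally invariant. We identify kernels with operators. Unless stated otherwise, the norm of a kernel is its $L^p\to L^{2n}$ norm.

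The kernel $G_0=|z-z'|^{-1}$ is Möbius invariant. It is therefore defined near the diagonal of any lcf manifold, and $m=(G-G_0)|_{\rm diag}$.

**The Euclidean inequality.** Let $S=Y_k(S^n)^{-1}$, and let $\mathcal B$ be the set of multiples of the *bubbles*
$$b(z)=\Big(\frac{\mu}{\mu^2+|z-\xi|^2}\Big)^{n-1/2},\qquad \xi\in\mathbb R^n,\ \mu>0.$$
They satisfy $G_0b=Cb^{p-1}$. Lieb's sharp inequality [Li], in the stable form due to Carlen [Ca, Theorem 1.5], states that on $\mathbb R^n$
$$\langle f,G_0f\rangle\le S\|f\|^2-c\inf_{b\in\mathcal B}\|f-b\|^2,\qquad c=c(n)>0.\tag{2.1}$$

**Young's inequality.** A kernel $H\ge0$ has norm at most
$$\Big(\sup_x\int H(x,y)^n\,dy\ \cdot\ \sup_y\int H(x,y)^n\,dx\Big)^{1/2n}.\tag{2.2}$$

**Localization.** Assume uniformly bounded geometry. Let $\sum\chi_a^2=1$, with a bounded number of terms, and suppose the derivatives of the $\chi_a$ of orders $1,\dots,k$ are $O(\eta)$, where $\eta\le1$. The Leibniz rule gives
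$$\Big|\langle u,Pu\rangle-\sum_a\langle\chi_au,P(\chi_au)\rangle\Big|\le C\eta\|u\|_{H^k}^2.\tag{2.3}$$
The same holds for the squared $H^k$ norm in place of $\langle u,Pu\rangle$. For small $\eta$, uniform coercivity on the supports of the $\chi_a$ therefore implies coercivity.

## 3. The model

Let $Z=\mathbb{RP}^{2k-3}\times\mathbb H^4$, with the standard metrics. For two points of $Z$, let $\theta\in[0,\pi/2]$ and $d$ be their distances in the two factors.

If $\rho$ is the distance to $\mathbb R^3\subset\mathbb R^n$, then
$$S^{2k-3}\times\mathbb H^4=(\mathbb R^n\setminus\mathbb R^3,\ \rho^{-2}|dz|^2).$$
So $Z$ is lcf. Its scalar curvature is $(2k-3)(2k-4)-12$, which is positive for $k\ge4$. The values of $G_0$ at the two lifts of a pair of points of $Z$ are
$$H_\mp=\big(2(\cosh d\mp\cos\theta)\big)^{-1/2}.$$

The next lemma is a special case of the factorization of Case and Malchiodi [CM].

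**Lemma 3.1.** On the product of a spherical harmonic $Y$ of degree $\ell$ and a $\lambda$-eigenfunction on $\mathbb H^4$, the operator $P$ acts by a fixed positive multiple of
$$\Pi_\ell(\lambda)=\prod_{i=0}^{k-1}\Big(\lambda+(\ell+2i-1)^2-\tfrac94\Big).$$
In particular, $\Pi_0(\lambda)$ is $(\lambda-\frac54)^2$ times a factor that is positive for $\lambda\ge0$.

*Proof.* By isometry invariance, $P$ is a polynomial in the two Laplacians. It therefore suffices to test it on $\rho^\beta Y$, for which $\lambda=\beta(3-\beta)$. In Euclidean space,
$$\Delta(\rho^\alpha Y)=(\ell-\alpha)(\ell+\alpha+2k-4)\rho^{\alpha-2}Y.$$
Applying this $k$ times, starting from $\alpha=\beta-\frac12$, gives the factor
$$\prod_{i=0}^{k-1}\big(\ell+2i+\tfrac12-\beta\big)\big(\ell+2i-\tfrac52+\beta\big)=\Pi_\ell(\lambda).\qquad∎$$

The radial eigenfunction on $\mathbb H^4$ with eigenvalue $5/4$ is
$$\phi(d)=\frac{\Phi(\tanh d)}{\sqrt{\cosh d}},\qquad \Phi(\tau)=\frac2\pi\int_{-1}^1\frac{\sqrt{1-t^2}}{\sqrt{1-\tau t}}\,dt.$$
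The function $\Phi$ is even and convex, so it increases from $\Phi(0)=1$ to $\Phi(1)=8\sqrt2/(3\pi)$. Also $\Phi'(\tau)\le C\log\frac2{1-\tau}$. Define
$$G_Z=H_-+H_+-\frac{3\pi}8\,\phi(d).$$

**Lemma 3.2.** The kernel $G_Z$ is a positive fundamental solution of $P$ on $Z$. It satisfies $G_Z\le Cd\,e^{-5d/2}$ for $d\ge1$, and its mass is
$$m_Z=\frac12-\frac{3\pi}8<-\frac23.$$

*Proof.* The sum $H_-+H_+$ is a fundamental solution, and $P\phi=0$ by Lemma 3.1. Write
$$G_Z=\Big(H_-+H_+-\sqrt{\tfrac{2}{\cosh d}}\Big)+\sqrt{\tfrac2{\cosh d}}\Big(1-\frac{\Phi(\tanh d)}{\Phi(1)}\Big).$$
The first term is nonnegative by convexity, and is $O(e^{-5d/2})$. The second is positive and $O(de^{-5d/2})$. The mass is the value of $G_Z-H_-$ at $d=\theta=0$. ∎

**Lemma 3.3.** For $f\ge0$ on $Z$,
$$\langle f,G_Zf\rangle+\frac1{10}\iint\frac{f(x)f(y)}{\sqrt{\cosh d}}\le S\|f\|^2.$$

*Proof.* We use a random hyperplane, as in Goemans–Williamson rounding. Lift $f$ to the product of a uniformly random hemisphere of $S^{2k-3}$ with $\mathbb H^4$, and extend it by zero. This preserves $\|f\|$. Two points lift to a pair at angle $\pi-\theta$ with probability $\theta/\pi$, and at angle $\theta$ otherwise. Averaging (2.1) gives $\langle f,\bar Gf\rangle\le S\|f\|^2$, where
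$$\bar G=\Big(1-\frac\theta\pi\Big)H_-+\frac\theta\pi H_+.$$
Now use
$$\frac\theta\pi H_-\le\frac{\theta}{2\pi\sin(\theta/2)\sqrt{\cosh d}}\le\frac1{2\sqrt{2\cosh d}},\qquad H_+\le\frac1{\sqrt{2\cosh d}}.$$
These bounds and $\Phi\ge1$ yield
$$\bar G-G_Z\ge\Big(\frac{3\pi}8-\frac3{2\sqrt2}\Big)\frac1{\sqrt{\cosh d}}\ge\frac1{10\sqrt{\cosh d}}.\qquad∎$$

Fix a small $\delta\in(0,\frac1{10})$ and a large $L_0$ such that
$$G_Z-G_0\le-\tfrac35\ \text{ if }\operatorname{dist}\le10\delta,\qquad G_Z\le\tfrac15\ \text{ if }d\ge L_0-1.\tag{3.1}$$

## 4. Compact quotients

We use the following theorem of Bergeron and Clozel [BC]: every closed congruence hyperbolic $4$-manifold has $\lambda_1\ge2$. Any uniform lower bound greater than $5/4$ would suffice.

**Proposition 4.1.** There are closed quotients $M_j$ of $Z$, which are flat $\mathbb{RP}^{2k-3}$-bundles over hyperbolic manifolds $N_j$, with these properties:

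- The volumes $V_j$ of $M_j$ tend to infinity.
- The injectivity radius of $N_j$ exceeds $R_j:=\frac15\log V_j-C$.
- $P\ge c>0$ on $L^2(M_j)$.

The constants $c$ and $C$ are independent of $j$.

*Proof.* **A finite group.** Fix a large prime $q\equiv1\pmod{8(2k-2)}$. Let $W\subset\mathbb F_q^\times$ be the subgroup of order $2k-2$. Let $F$ be the group of maps $x\mapsto ax+b$ with $a\in W$ and $b\in\mathbb F_q$.

Since $-1\in W$, the real functions on $\mathbb F_q$ with Fourier transform supported in $W$ form an orthogonal representation of $F$ of dimension $2k-2$. It is irreducible, because its complexification is a sum of distinct characters of the translation group, permuted transitively by $W$. The inclusions $F\subset GL_2(\mathbb F_q)\subset Sp_4(\mathbb F_q)$ embed $F$ in $PSp_4(\mathbb F_q)\cong\Omega_5(\mathbb F_q)$.

**The lattices.** Let $\mathcal O=\mathbb Z[\sqrt2]$ and $\mathsf Q=x_1^2+\dots+x_4^2-\sqrt2x_5^2$. The group $SO(\mathsf Q,\mathcal O)$ is a cocompact lattice in $SO(4,1)$. It is finitely generated, so its spinor norms form a finite set of square classes. Each nontrivial class remains nontrivial at some odd prime, and can thus be excluded by a congruence condition. Hence there is a torsion-free congruence subgroup $\Lambda$ whose elements lift to $\mathrm{Spin}(\mathsf Q,\mathbb Q(\sqrt2))$.

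Let $\mathfrak q$ be a prime above $q$, and let $\mathfrak p_j$ be primes with norms $\mathrm N\mathfrak p_j\to\infty$. By strong approximation for the spin group, the reduction of $\Lambda(\mathfrak p_j)$ modulo $\mathfrak q$ contains $\Omega_5(\mathbb F_q)$. Let $\Gamma_j\subset\Lambda(\mathfrak p_j)$ be the preimage of $F$. Put
$$N_j=\mathbb H^4/\Gamma_j,\qquad M_j=Z/\Gamma_j,$$
where $\Gamma_j$ acts on $\mathbb{RP}^{2k-3}$ through $F$. Then $V_j\le C(\mathrm N\mathfrak p_j)^{10}$.

**The injectivity radius.** We use the argument of Buser–Sarnak and Murillo [Mu]. An element $1\ne\gamma\in\Gamma_j$ has a lift $\tilde\gamma\equiv1\bmod\mathfrak p_j$. Its trace $\tau$ in the four-dimensional spin representation lies in $\mathcal O$ and equals the trace of $\tilde\gamma^{-1}$. Hence
$$2(\tau-4)=\operatorname{tr}\big((\tilde\gamma-1)^2\tilde\gamma^{-1}\big)\in\mathfrak p_j^2.$$
The Galois conjugate group is compact, so the conjugate of $\tau-4$ lies in $[-8,0)$. Thus $|\tau-4|\ge(\mathrm N\mathfrak p_j)^2/8$. If $t$ is the translation length of $\gamma$, then $|\tau|\le4\cosh(t/2)$. Therefore $t/2\ge2\log\mathrm N\mathfrak p_j-C$, which proves the first two assertions.

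**Coercivity.** Functions on $M_j$ are the $F$-invariant functions on $\mathbb{RP}^{2k-3}\times(\mathbb H^4/\Lambda(\mathfrak p_j\mathfrak q))$. In their joint spectrum, $\ell$ is even and $\lambda\in\{0\}\cup[2,\infty)$. The pair $(\ell,\lambda)=(2,0)$ does not occur, since an irreducible orthogonal representation has no nonzero invariant trace-free quadratic form.

We have $\Pi_0(0)>0$. In all remaining cases $\lambda\ge2$ or $\ell\ge4$, and every factor of $\Pi_\ell(\lambda)$ is at least $3/4$. ∎

On $M_j$, let $d$ denote the distance between projections to $N_j$. Fix a smooth cutoff $0\le\zeta\le1$ equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Then $E_j=\zeta(d-R_j)G_Z$ is a well-defined nonnegative symmetric kernel on $M_j$.

**Proposition 4.2.** For large $j$ there is a smooth symmetric kernel $K_j\ge0$ on $M_j$, supported in $\{d\ge L_0\}$, such that $K_j1>0$ and $P-K_j>0$. The kernel $\mathcal G_j$ of $(P-K_j)^{-1}$ satisfies, uniformly on $M_j\times M_j$,
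$$\mathcal G_j=E_j+(1+o(1))V_j^{-1/3}.\tag{4.1}$$

*Proof.* We drop the index $j$. Put $E_y=E(\cdot,y)$ and $e_y=PE_y-\delta_y$. Lemma 3.2, interior estimates and the volume growth $e^{3d}$ give
$$\|e_y\|_\infty\le CRe^{-5R/2},\quad\|e_y\|_2\le CRe^{-R},\quad\|E_y\|_1\le CRe^{R/2},\quad\|E_y\|_2\le C.$$
Since $G_y=E_y-P^{-1}e_y$, we obtain $\|G_y\|_2\le C$ and
$$G(x,y)-E(x,y)=-\langle E_x,e_y\rangle+\langle e_x,P^{-1}e_y\rangle=O(R^2e^{-2R})=o(V^{-1/3}).\tag{4.2}$$

Fix a compactly supported smooth function $0\le\psi\le1$ equal to $1$ on $[0,L_0]$. The operator $\Psi$ with kernel $\psi(d)$ is uniformly bounded on $L^2$, and $\Psi1$ is a constant independent of $j$. So is $P1>0$.

Put $K=\kappa(1-\psi(d))$, and choose $\kappa$ so that $(P-K)1=V^{-2/3}$. Then $0<\kappa=O(1/V)$. On functions of mean zero, $P-K$ agrees with $P+\kappa\Psi\ge c/2$. Thus $P-K>0$, and the inverses of these two operators differ by the constant kernel $V^{-1/3}+O(1/V)$. Finally,
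$$(P+\kappa\Psi)^{-1}-G=-\kappa\,G\Psi(1+\kappa G\Psi)^{-1}G$$
has kernel $O(1/V)$, because $\|G_y\|_2\le C$. Together with (4.2), this proves (4.1). ∎

By (4.2), the manifolds $M_j$ already have negative mass everywhere. We still have to arrange $G>0$ and the sharp Sobolev inequality. The next lemma is an instance of Lions' concentration–compactness method.

**Lemma 4.3.** Let $f_j\ge0$ on $M_j$, with $\|f_j\|=1$. Then $\limsup\langle f_j,\mathcal G_jf_j\rangle\le S$. If the limit is $S$, then along a subsequence there are points $o_j$ such that $\int_{B_\eta(o_j)}f_j^p\to1$ for every $\eta>0$.

*Proof.* Since $(\int f_j)^2\le V_j^{1/n}$, we may replace $\mathcal G_j$ by $E_j$. By (2.2), the norm of $E_j1_{d>L}$ tends to zero as $L\to\infty$, uniformly in $j$.

Cover $N_j$ by unit balls whose concentric balls of radius $L+1$ have overlap at most $C_L$. Let $\Omega_a\subset M_j$ be the preimages of the larger balls. For large $j$, Lemma 3.3 gives
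$$\langle f_j,(E_j1_{d\le L})f_j\rangle\le S\sum_a\|f_j1_{\Omega_a}\|^2\le C_L\max_a\|f_j1_{\Omega_a}\|^{2-p}.\tag{4.3}$$
So $S_*:=\max(S,\limsup\|E_j\|)$ is finite. It suffices to prove that if $\langle f_j,E_jf_j\rangle\to S_*$ along a subsequence, then $S_*=S$ and concentration occurs.

By (4.3), we can choose base points so that, after identifying their neighbourhoods with subsets of $Z$, the measures $f_j^p$ subconverge to a measure $\nu$ of mass $\vartheta>0$. Take $L_j\to\infty$ slowly. Let $f_j'$ and $f_j''$ be the restrictions of $f_j$ to the sets $d<L_j$ and $d>2L_j$, measured from the base point. Then $\|f_j'\|^p\to\vartheta$ and $\|f_j''\|^p\to1-\vartheta$, and their interaction tends to zero. By Lemma 3.3,
$$S_*\le S\vartheta^{2/p}+S_*(1-\vartheta)^{2/p}-\frac1{10}\limsup\iint\frac{f_j'(x)f_j'(y)}{\sqrt{\cosh d}}.$$
Since $2/p>1$, this forces $\vartheta=1$, $S_*=S$, and $f_j'\to0$ in $L^1_{\rm loc}$.

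If $\nu$ were not a Dirac mass, some ball $A$ would satisfy $\nu(\partial A)=0$ and $0<\nu(A)<1$. The interaction between $A$ and its complement would tend to zero. Indeed, after discarding a thin neighbourhood of $\partial A$ and the exterior of a large compact set, the kernel between them is bounded. We would get $1\le\nu(A)^{2/p}+(1-\nu(A))^{2/p}$, which is false. ∎

## 5. Realizing a nonlocal operator by handles

This section is in the spirit of Khruslov's homogenization of the Laplacian on manifolds with many handles.

Let $M$ be closed and connected, with $P>0$, and let $O\subset M$ be an open lcf subset. Let $K\in C_c^\infty(O\times O)$ be symmetric, nonnegative and nonzero, with $P-K>0$. Write $\mathcal G=(P-K)^{-1}$. The kernel $\mathcal G-G=GK\mathcal G$ is smooth. In this section constants may depend on $M$ and $K$, and $o(1)$ refers to $\varepsilon\to0$.

**The points.** Choose finitely many points $x_i$, paired by a fixed-point-free involution $i\mapsto\bar i$, such that:

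- The points are $s$-separated, where $s=c\varepsilon^{1/n}$.
- The pairs $(x_i,x_{\bar i})$ lie within $o(1)$ of $\operatorname{supp}K$.
- We have
$$\varepsilon\sum_i\delta_{(x_i,x_{\bar i})}\rightharpoonup K(x,y)\,dx\,dy.\tag{5.1}$$

To do this, partition $M$ into small cells $Q_a$. For $a<b$, join $Q_a$ to $Q_b$ by $\lfloor\varepsilon^{-1}\iint_{Q_a\times Q_b}K\rfloor$ pairs. Each cell receives at most $C|Q_a|/\varepsilon$ points, so the points can be $s$-separated when $\varepsilon$ is small. Then let the mesh tend to zero slowly.

**The manifold.** Take uniformly controlled flat conformal charts $z_i$, centred and isometric at $x_i$. Let $D=M\setminus\bigcup\{|z_i|<\varepsilon\}$. Glue its boundary spheres in pairs by the inversions $x\mapsto x^*$, where
$$z_{\bar i}(x^*)=\varepsilon^2z_i(x)/|z_i(x)|^2.$$
The result is a closed conformal manifold $X$, which is lcf if $M$ is.

For an auxiliary radius $r\in[\varepsilon^{2/5},\varepsilon^{1/3}]$, put
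$$B_i=\{|z_i|<r\},\qquad A_i=\{\varepsilon^2/r<|z_i|<r\}.$$
Since $r=o(s)$, the balls $B_i$ are disjoint. The conformal projection $\pi:D\cup\bigcup A_i\to X$ identifies $A_i$ with $A_{\bar i}$. We call their common image a *handle*.

In pointwise formulas in this section, we use $|dz_i|^2$ to trivialize densities on $B_i$, and $g$ elsewhere. On $B_i$ these two trivializations differ by $1+O(r)$.

For a source $f$ on $X$, let $\tilde f=\pi^*f$, extended by zero to $M$. Then $\|\tilde f\|^p\le2\|f\|^p$. For $y\in D\cap B_i$,
$$\tilde\delta_y=\delta_y+w(y)\delta_{y^*},\qquad w(y)=\varepsilon/|z_i(y)|\le1.$$
For all other $y\in D$, $\tilde\delta_y=\delta_y$.

Let $\hat G$ and $\hat{\mathcal G}$ be obtained from $G$ and $\mathcal G$ by subtracting $G_0$ on each $B_i\times B_i$. Then
$$|\hat G(x,y)|+|\hat{\mathcal G}(x,y)|\le\frac C{r+\operatorname{dist}(y,x_i)}\qquad\text{if }|z_i(x)|<r/2.\tag{5.2}$$
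Let $\mathcal N$ be the kernel on $X$ that equals $G_0$ on pairs of points in the same handle, and is zero otherwise.

**Proposition 5.1.** For small $\varepsilon$, $P>0$ on $X$. Uniformly in $x,y\in D$ and in $r$,
$$G_X(x,y)=\mathcal N(x,y)+\langle\tilde\delta_x,\hat{\mathcal G}\tilde\delta_y\rangle+o(1).\tag{5.3}$$
If $\inf\mathcal G>0$, then $G_X>0$. If $Y_1(M)>0$, then $Y_1(X)>0$.

*Proof.* Keep the points and $r$ fixed, and allow the gluing radius to be $\rho=t\varepsilon$, with $0<t\le1$. In Steps 1–3 we prove that $P$ is invertible on $X$, and that (5.3) holds with $tK$ in place of $K$, uniformly in $t$.

**Step 1: the method of images.** Let $\mathcal A$ be the Banach space of tuples $a=(a_i)$ of bounded solutions of $\Delta^ka_i=0$ on $\{|z_i|<2\rho\}$, with the supremum norm. Write $v^*(z)=\rho|z|^{-1}v(\rho^2z/|z|^2)$ for the Kelvin transform. Fix a cutoff $\chi$ equal to $0$ on $[0,0.6]$ and to $1$ on $[0.7,\infty)$. Put
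$$\sigma_i=P\big(\chi(|z_i|/\rho)\,a_{\bar i}^*\big),\qquad\sigma(a)=\sum_i\sigma_i.$$
The source $\sigma_i$ is supported in $\{|z_i|\le0.7\rho\}$. By Liouville's theorem, $G_0\sigma_i=\chi a_{\bar i}^*$ on $\mathbb R^n$. The behaviour at infinity and interior estimates give
$$\int\sigma_i=\rho\,a_{\bar i}(0),\qquad\int|\sigma_i|\le C\rho\|a_{\bar i}\|_\infty.\tag{5.4}$$

Given $y\in D$, consider the equations
$$a_i=\hat G\big(\tilde\delta_y+\sigma(a)\big)\quad\text{on }\{|z_i|<2\rho\}.\tag{5.5}$$
Write them as $a=a^0+\mathcal Ta$. The operator $\mathcal T$ is compact, because $(\mathcal Ta)_i$ extends polyharmonically to $B_i$.

Suppose that $a$ solves (5.5), and put $u=G(\tilde\delta_y+\sigma(a))$. Near $|z_i|=\rho$,
$$u=G_0(1_{B_i}\tilde\delta_y)+a_{\bar i}^*+a_i.$$
The Kelvin transform exchanges this expression with the one for $\bar i$. Hence $u|_D$ descends to a solution of $Pu=\delta_y$ on $X$, and
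$$u(x)=\mathcal N(x,y)+\big\langle\tilde\delta_x,\hat G(\tilde\delta_y+\sigma(a))\big\rangle.\tag{5.6}$$

**Step 2: compactness.** By separation and $\varepsilon/r^2\to0$, for each $\eta>0$ we have, uniformly in $x$,
$$\varepsilon\sum_{\operatorname{dist}(x,x_i)<\eta}\big(r+\operatorname{dist}(x,x_i)\big)^{-2}\le C\eta^{n-2}+o(1).\tag{5.7}$$
Consider any sequence with $\varepsilon\to0$ and $t\to t_0\in[0,1]$. Call a corresponding sequence $a\in\mathcal A$ *admissible* if, for some possibly varying points $y_1,y_2$,
$$\|a_i\|_\infty\le C\sum_{l=1}^2\big(r+\operatorname{dist}(x_i,y_l)\big)^{-1}.$$
Bounded sequences are admissible, and so is $a^0$, by (5.2).

For admissible $a$, the measures $\sigma(a)$ are bounded, so they subconverge to some $\sigma_\infty$. By (5.2), (5.4), (5.7) and Cauchy–Schwarz, the sources within distance $\eta$ of $x$ contribute at most $C\eta^{(n-2)/2}+o(1)$ to $\hat G\sigma(a)(x)$. Away from the diagonal, $G$ is continuous. Therefore
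$$\hat G\sigma(a)\to h:=G\sigma_\infty\quad\text{uniformly on }M,$$
and $h$ is continuous.

Suppose in addition that $a_i(0)=(\hat G\beta+h)(x_i)+o(1)$, where $\beta$ is either $0$ or $\tilde\delta_y$, and $\beta\rightharpoonup\beta_\infty$. Then (5.1) and (5.4) give $\sigma_\infty=t_0K(G\beta_\infty+h)$. Here (5.7) controls the singularities of $G\beta$. Consequently
$$(P-t_0K)(G\beta_\infty+h)=\beta_\infty.\tag{5.8}$$

**Step 3: solving (5.5).** Suppose $\|a\|_\infty=1$ and $(1-\mathcal T)a\to0$ along a sequence. Step 2 applies with $\beta=0$, and it gives a nonzero $h$ with $(P-t_0K)h=0$. This is impossible, since $P-t_0K>0$. By the Fredholm alternative, $1-\mathcal T$ has a uniformly bounded inverse for small $\varepsilon$.

Thus (5.5) is solvable for every $y$. It follows that $P$ has no kernel on $X$ and that $u=G_X(\cdot,y)$.

By Step 2, $\mathcal Ta^0$ is bounded. Hence the solution $a=a^0+(1-\mathcal T)^{-1}\mathcal Ta^0$ is admissible. Applying (5.8) along arbitrary subsequences gives, uniformly,
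$$\hat G\sigma(a)=\big((P-tK)^{-1}-G\big)\tilde\delta_y+o(1).$$
Substituting in (5.6) proves (5.3).

**Step 4: $P>0$ on $X$.** Fix $\varepsilon$. Since $P$ is invertible for every $t\in(0,1]$, its number of negative eigenvalues is independent of $t$. So it suffices to treat very small $t$.

Give $M\setminus\{x_i\}$ a conformal metric with cylindrical ends $|dz_i|^2/|z_i|^2$. Since $P>0$ on $M$ and $n>2k$, the Hardy–Rellich inequalities show that $P$ is coercive in the $H^k$ norm of this metric. As $t\to0$, the manifold $X$ is obtained by gluing longer and longer pieces of these ends isometrically. Apply (2.3) with two slowly varying cutoffs, one supported in the interior of $D$ and one in the handles. Each component of their supports embeds in $M\setminus\{x_i\}$. Hence $P>0$ on $X$.

From now on, $t=1$.

**Step 5: $G_X>0$.** The first two terms of (5.3) add up to $\langle\tilde\delta_x,\mathcal G^\sharp\tilde\delta_y\rangle$, where
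$$\mathcal G^\sharp=\mathcal G-\tfrac12\sum_i1_{B_i\times B_i}G_0.$$
On $B_i\times B_i$ this kernel is at least $1/(4r)-C$. So if $\inf\mathcal G>0$, then $G_X\ge\inf\mathcal G-o(1)>0$.

**Step 6: $Y_1(X)>0$.** Let $L$ be the conformal Laplacian. If $Y_1(M)>0$, there is a density $v_0>0$ of weight $1-n/2$ with $Lv_0>0$. In each flat chart, add to it
$$2v_0(x_i)\big(1-\chi(|z_i|/r)\big)(\varepsilon/|z_i|)^{n-2},$$
and call the result $v$. On $D$,
$$Lv=Lv_0+O(\varepsilon^{n-2}r^{-n})>0.$$
At $|z_i|=\varepsilon$, the radial derivative of $|z_i|^{(n-2)/2}v$ is negative. So $v$ defines a metric on $D$ with positive scalar curvature and mean-convex boundary.

Therefore the conformally invariant quadratic form of $L$ on $D$, including its boundary mean curvature term, is positive. In a smooth metric on $X$, the boundary terms cancel in pairs for functions on $X$. Hence $L>0$ on $X$. ∎

## 6. Proof of Theorem A

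Apply §5 to $(M_j,K_j)$, using charts that are all equivalent under local isometries of $Z$. Choose $\varepsilon=\varepsilon_j$ so small that the $x_i$ are $1/j$-dense. Require also that each error used below which tends to zero with $\varepsilon$, for fixed $j$, is at most $1/V_j$. Call the resulting manifold $X_j$.

We usually drop the index $j$, and $o(1)$ now refers to $j\to\infty$. By (3.1) and (4.1), for large $j$,
$$\mathcal G\ge\tfrac12V^{-1/3},\qquad\mathcal G-G_0\le-\tfrac12\ \text{ if }\operatorname{dist}\le10\delta,\qquad\mathcal G\le\tfrac14\ \text{ if }d\ge L_0-1.\tag{6.1}$$

Proposition 5.1 gives (P) and assertion 3. Paired points satisfy $d\ge L_0-o(1)$. So (5.3) and (6.1) give
$$m_X\le-\tfrac12(1-w+w^2)+o(1)<0,$$
where $w=0$ outside the handles. This is assertion 1.

For assertion 2, we claim that for large $j$,
$$\langle f,G_Xf\rangle<S\|f\|^2\qquad\text{for all }f\ne0.\tag{6.2}$$
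Given (6.2), take $f=|u|^{2n-2}u$ in $\langle f,u\rangle^2\le\langle f,G_Xf\rangle\langle u,Pu\rangle$. This yields $\|u\|_{2n}^2<S\langle u,Pu\rangle$ for all $u\ne0$. Test functions supported in a flat chart give $Y_k(X)\le1/S$. Assertion 2 follows.

Suppose that (6.2) fails along a subsequence. Since $G_X>0$, there are $f\ge0$ with $\|f\|=1$ and $\langle f,G_Xf\rangle\ge S$. By (5.3), for $f_1,f_2\ge0$,
$$\langle f_1,G_Xf_2\rangle\le\langle f_1,\mathcal Nf_2\rangle+\langle\tilde f_1,\hat{\mathcal G}\tilde f_2\rangle+V^{-1}\int\tilde f_1\int\tilde f_2.\tag{6.3}$$
Since $|\hat{\mathcal G}|\le\mathcal G$, the norms of the operators $G_X$ are uniformly bounded.

**Step 1: $f$ concentrates in one piece.** Put $T=\log(1/\varepsilon)$. The interval $[\varepsilon^{2/5},\varepsilon^{1/3}]$ contains an unbounded number of disjoint intervals $(r/T,r)$. So we can choose $r$ such that $f$ has norm $o(1)$ on $\bigcup_i\{r/T<|z_i|<r\}$. Then
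$$f=f_0+\sum_Hf_H+o(1)\quad\text{in }L^p.$$
Here $f_0$ is the part outside the handles. The function $f_H$ is the part in the middle of the handle $H$, and its lift is supported in $\bigcup_i\{|z_i|\le r/T\}$.

Restrict $|\hat{\mathcal G}(x,y)|$ to $x$ in this last set. By (5.2) and separation, the two suprema in (2.2) are at most
$$C_jT\qquad\text{and}\qquad C_j(r/T)^n(r^{-n}+Ts^{-n})\le C_jT^{-n}.$$
So the norm of the restricted kernel tends to zero with $\varepsilon$. By (6.3), (2.1) and Lemma 4.3,
$$S\le\langle f_0,\mathcal Gf_0\rangle+\sum_H\langle f_H,G_0f_H\rangle+o(1)\le S\Big(\|f_0\|^2+\sum_H\|f_H\|^2\Big)+o(1).$$
The $p$-th powers of these norms have sum at most $1$, and $p<2$. Hence one piece has norm tending to $1$ and energy tending to $S$.

**Step 2: $f$ is close to a bubble.** We find a chart $z$, an index $i$, and a positive $b\in\mathcal B$ with parameters $(\xi,\mu)$, such that the dominant piece is $o(1)$-close to $b$. Writing $\xi_l=z(x_l)$ for the points in the chart, we will also have
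$$\mu+|\xi|+|\xi_i|\to0,\qquad\mu+|\xi-\xi_i|\ge c\varepsilon,\qquad\mu+|\xi-\xi_l|\ge c|\xi_l-\xi_i|.\tag{6.4}$$

Suppose first that the dominant piece is $f_0$. Centre the chart at the point given by Lemma 4.3. There $\mathcal G\le G_0$, so (2.1) provides $b$, with $\mu+|\xi|\to0$. Choose $\xi_i$ nearest to $\xi$. Since $f_0$ vanishes on $B_i$, we have $\mu+|\xi-\xi_i|\ge cr$. Thus (6.4) holds.

Suppose instead that the dominant piece is $f_H$, with $H=\pi(A_i)$. Take $z=z_i$. Then (2.1) provides $b$, with $\mu+|\xi|=O(r)$. The gluing inversion replaces $\mu^2+|\xi|^2$ by $\varepsilon^4/(\mu^2+|\xi|^2)$. After exchanging $i$ and $\bar i$ if necessary, we have $\mu^2+|\xi|^2\ge\varepsilon^2$, and again (6.4) holds.

In both cases, put
$$U=\{|z|<\delta\}\setminus\Big(\{|z_i|\le\varepsilon^2/r\}\cup\bigcup_{l\ne i}B_l\Big).$$
The map $\pi$ is injective on $U$. Let $f'=f1_{\pi(U)}$ and $f''=f-f'$, so that $\|f''\|\to0$. We have $\tilde f'=h+h^*$, where $h$ is supported in $U$ and $h^*$ is the copy of $h1_{A_i}$ in $A_{\bar i}$.

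Regard $h$ as a source on $\mathbb R^n$. Replace $b$ by an element of $\mathcal B$ that minimizes $e:=\|h-b\|$ up to a factor of $2$. Then $e\to0$. This replacement changes $\xi$ and $\mu$ by $o(\mu)$, so (6.4) persists.

We have $b^p\le C\mu(\mu+|z-\xi|)^{-n-1}$. By (6.4) and separation,
$$\int_{\mathbb R^n\setminus U}b^p\le C\mu^n+C\mu\big(\varepsilon^{n-1}r^{-n}+r^ns^{-n-1}\big)=o(\mu).\tag{6.5}$$
The last equality uses $n\ge5$ and $\varepsilon^{2/5}\le r\le\varepsilon^{1/3}$.

**Step 3: the negative mass dominates the errors.** Put $I=\int h$ and $I^*=\int h^*$. Integrating over $B_\mu(\xi)$ and using $e\to0$ gives $I\ge c\sqrt\mu$. By (6.3), (6.1) and (2.1),
$$\begin{aligned}\langle f',G_Xf'\rangle&\le\langle h,\mathcal Gh\rangle+2\langle h,\mathcal Gh^*\rangle+\langle h^*,(\mathcal G-G_0)h^*\rangle+V^{-1}(I+I^*)^2\\&\le\langle h,G_0h\rangle-\tfrac15I^2\\&\le S\|f'\|^2-ce^2-c\mu.\end{aligned}\tag{6.6}$$

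Next we estimate the interaction of $f'$ and $f''$. They meet no common handle, and $\tilde f''$ vanishes on $U\cup B_{\bar i}$. Since $V^{-1}\le\mathcal G$, (6.3) gives
$$\langle f',G_Xf''\rangle\le C\|f''\|\Big(\|\mathcal Gh\|_{L^{2n}(M\setminus U)}+\|\mathcal Gh^*\|_{L^{2n}(M\setminus B_{\bar i})}\Big).$$
On $\{|z|<2\delta\}$ we have $\mathcal Gh\le G_0h$. Outside this set, (4.1) and Lemma 3.2 bound the $L^{2n}$ norm of $\mathcal Gh$ by $CI$, and $I\le C\|G_0h\|_{L^{2n}(|z|>\delta)}$. The same argument, followed by inversion, gives
$$\|\mathcal Gh^*\|_{L^{2n}(M\setminus B_{\bar i})}\le C\|G_0h^*\|_{L^{2n}(|z_{\bar i}|>r)}\le C\|G_0h\|_{L^{2n}(|z_i|<\varepsilon^2/r)}.$$
Using $G_0b=Cb^{p-1}$ and (6.5), we conclude that
$$\langle f',G_Xf''\rangle\le C\|f''\|\,\|G_0h\|_{L^{2n}(\mathbb R^n\setminus U)}\le C\|f''\|\big(e+o(\mu^{1/2n})\big).\tag{6.7}$$

Finally, $\|f'\|^2\le1-\|f''\|^p$ and $\langle f'',G_Xf''\rangle\le C\|f''\|^2$. Combine these with (6.6), and apply Young's inequality with exponents $p$ and $2n$ to (6.7). The result is
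$$\langle f,G_Xf\rangle-S\le\Big(C\|f''\|^2-\frac S2\|f''\|^p\Big)+\big(Ce^{2n}-ce^2\big)-(c-o(1))\mu<0.$$
This contradiction proves (6.2), and with it Theorem A. ∎

## 7. Proof of Theorem B

Now $k=3$ and $n=7$. The model $Z$ has negative scalar curvature, so we shrink its projective factor outside a large ball.

**Step 1: a family of products.** For $0\le\tau\le\frac14$, let
$$g_\tau=(1+5\tau)^{-1}g_{\mathbb{RP}^3}+g_{\mathbb H^4}.$$
On the two factors, the Schouten tensor $\mathsf A$ has eigenvalues $\frac12(1+3\tau)$ and $-\frac12(1+\tau)$. The Bach tensor $\mathsf B$ has eigenvalues $4\tau(1+2\tau)$ and $-3\tau(1+2\tau)$. Put $J=\operatorname{tr}\mathsf A=\frac12(5\tau-1)$, and let $L=\Delta+\frac52J$ be the conformal Laplacian.

In this step we omit the normalizing constant of $P$. For parallel curvature and $n=7$, the formula for the sixth-order operator [CH, (1-1)–(1-2)] reads
$$\begin{aligned}P={}&L^3-4L\big(4d^*\mathsf Ad+J^2+3|\mathsf A|^2\big)+d^*\big(48\mathsf A^2+\tfrac{16}3\mathsf B\big)d\\&+8\operatorname{tr}\mathsf A^3+\tfrac83\langle\mathsf A,\mathsf B\rangle+16J|\mathsf A|^2,\end{aligned}$$
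where $d$ is the exterior derivative.

Let $\sigma,\lambda\ge0$ be eigenvalues of the Laplacians of the two factors. Either $\sigma=0$ or $\sigma\ge8(1+5\tau)$. On the joint eigenspace, $L=\sigma+\lambda+\frac54(5\tau-1)$ and
$$P=L\big[L^2-8(1+3\tau)L+16(1+2\tau)(\lambda-2+\tau)\big]+\Theta,$$
where
$$\Theta=\Big(12(1+3\tau)^2+\tfrac{64}3\tau(1+2\tau)\Big)\sigma+(12+8\tau-20\tau^2)\lambda-15+65\tau+395\tau^2+515\tau^3.$$

Suppose $\sigma\ne0$. Then $\Theta>0$ and $L-8(1+3\tau)\ge\lambda-\frac54$. So the bracket is positive if $\lambda\ge2$. If $\tau=\frac14$, then $L\ge18$, and the bracket is at least $72-42>0$ for every $\lambda\ge0$.

Suppose $\sigma=0$. Eliminating $\lambda$ gives
$$P=\big(8L^2-100\tau L+320\tau^2\big)+\big(L^3+8\tau L^2-188\tau^2L+640\tau^3\big).$$
This is positive for $-\frac54\le L<0$, since $L^3+8L^2>0$ and the other terms are nonnegative. The first parenthesis is a positive definite quadratic form in $(L,\tau)$. For $L\ge0$, put $v=L-6\tau$. The second parenthesis then equals
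$$Lv^2+\tau(20v^2+16\tau v+16\tau^2)\ge0.$$
So $P>0$ unless $\tau=0$ and $\lambda=\frac54$.

The spectrum of $\mathbb H^4$ is $[\frac94,\infty)$. Using ellipticity, we obtain three facts:

- $P$ and $L$ are uniformly coercive on $(\mathbb{RP}^3\times\mathbb H^4,g_\tau)$ for $0\le\tau\le\frac14$.
- For $\tau=\frac14$, they are uniformly coercive on $\mathbb{RP}^3\times N$, for every closed hyperbolic $4$-manifold $N$.
- $P1\ge c>0$ for $0\le\tau\le\frac14$.

**Step 2: a warped product.** Choose $N$ with injectivity radius greater than $5R$, and let $\varrho$ be the distance from a base point. On $M=\mathbb{RP}^3\times N$, use the metric $g_\tau$ with $\tau=\tau_0(\varrho/R)$. Here $\tau_0$ is a fixed smooth nondecreasing function, equal to $0$ on $[0,2]$ and to $\frac14$ on $[3,\infty)$.

Apply (2.3) with a fixed, sufficiently fine partition by functions of $\varrho/R$. One cutoff is supported in $\{\varrho>3R\}$. The others are supported in $\{\varrho<4R\}$, in regions where the metric is $C^\infty$-close to one of the products of Step 1. It follows that $P$ and $L$ are uniformly coercive on $M$ for large $R$.

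By elliptic regularity, $P^{-1}:L^2\to L^\infty$ is uniformly bounded. Cutting off a local fundamental solution therefore gives $G\ge-C_0$, with $C_0>0$ independent of $R$. If $\varrho(y)\le R$, the parametrix of §4 gives
$$G(\cdot,y)=\zeta(d-R)G_Z(\cdot,y)+O(Re^{-R})\quad\text{on }M.$$

Let $f=f_0(\varrho/R)$, where $f_0\ge\frac12$ is smooth, equals $\frac12$ near $0$, and equals $C_0+1$ on $[1,\infty)$. Then $Pf=f\,P_{g_\tau}1+O(1/R)$. Fix a point $o$ with $\varrho(o)=0$. For a large $R$, which we now fix,
$$Pf>0,\qquad G(x,y)+f(x)f(y)>\tfrac18,\qquad m(o)+f(o)^2<-\tfrac13.\tag{7.1}$$

**Step 3: flattening near a point.** In normal coordinates at a point other than $o$, interpolate between the Euclidean metric on $B_\eta$ and $g$ outside $B_{2\eta}$. Call the result $g_\eta$. We claim that, as $\eta\to0$:

- the conditions $P>0$ and $Y_1>0$ persist;
- $m_\eta(o)\to m(o)$;
- $\min(G_\eta,\Lambda)\to\min(G,\Lambda)$ uniformly, for every constant $\Lambda$.

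We have $P_\eta-P=\sum_{l\le6}c_l\nabla^l$, with $|c_l|\le C\eta^{l-4}1_{B_{2\eta}}$. By the Sobolev and Hölder inequalities, $P_\eta\to P$ in norm as operators $W^{6,5/4}\to L^{5/4}$. The same holds along the segment of metrics from $g$ to $g_\eta$, so $P_\eta>0$. The scalar curvatures stay bounded and change only on $B_{2\eta}$, so $Y_1>0$ persists.

For $y\notin B_{4\eta}$,
$$\|(P_\eta-P)G(\cdot,y)\|_{5/4}\le C\eta^{-5+28/5}\to0.$$
Since $W^{6,5/4}\subset C^0$, symmetry shows that $G_\eta-G\to0$ uniformly outside $B_{4\eta}\times B_{4\eta}$.

For the remaining pairs, rescale by $\eta$. The rescaled metrics converge smoothly to the Euclidean metric. For $|z'|\le4$, the fundamental solutions $\eta G_\eta(\eta z,\eta z')$ converge to $|z-z'|^{-1}$ near $|z|=5$. Uniqueness and stability for the Dirichlet problem on $B_5$ then give $G_\eta=(1+o(1))/\operatorname{dist}$ on $B_{4\eta}\times B_{4\eta}$. This proves the claim.

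**Step 4: attaching handles.** We have $f=G(Pf)$ with $Pf>0$. Truncate $G$ from above at a large height and take Riemann sums. For any $\eta_0>0$, this gives a positive combination $\beta_0$ of finitely many Dirac masses, located away from $o$, such that
$$\min(G,\Lambda)\beta_0>f-\eta_0\ \text{ on }M,\qquad G\beta_0(o)<f(o)+\eta_0.$$
Flatten the metric near these finitely many points by Step 3. Then smooth $\beta_0$ to a function $\beta\ge0$ supported in the flat balls.

Write $P$ and $G$ for the new operator and Green function, and put $f_1=G\beta$. We can arrange that $f_1>f-2\eta_0$ and $f_1(o)<f(o)+2\eta_0$. For small $\eta_0$, (7.1) then gives
$$\inf(G+f_1\otimes f_1)>0,\qquad m(o)+f_1(o)^2<0.$$
Put
$$K=\frac{\beta\otimes\beta}{1+\langle\beta,G\beta\rangle}.$$
Direct multiplication shows that $(P-K)^{-1}=G+f_1\otimes f_1$. In particular $P-K>0$.

Proposition 5.1 now gives a manifold $X$ satisfying (P) and $Y_1>0$. A neighbourhood of $o$ is conformally flat and is untouched by the handles. By (5.3),
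$$m_X(o)=m(o)+f_1(o)^2+o(1)<0.\qquad∎$$

## 8. Proof of Theorem C

We combine the conformal blow-up used in [HR, HY] with a Bochner identity used by Gursky [Gu].

Fix $o\in M$, and take $g$ flat near $o$. Let $\Gamma=|z|^{2-n}+\text{smooth}$ be the positive Green function of the conformal Laplacian with pole $o$. The metric $\hat g=\Gamma^{4/(n-2)}g$ on $M\setminus\{o\}$ is scalar-flat, lcf and asymptotically Euclidean. Its Schouten tensor satisfies $\nabla^l\mathsf A=O(|x|^{-n-l})$ at infinity.

Put $\varphi=\Gamma^{(n-6)/(n-2)}$. Then $\varphi=|z|^{6-n}+O(|z|^4)$, with the corresponding derivative bounds. Hence
$$P\varphi=\delta_o+\Xi,\qquad\Xi=O(|z|^{-2}).$$
By conformal covariance, $\int\varphi\,\Xi\,dv_g=\int P_{\hat g}1\,dv_{\hat g}$.

The function $v=G(\cdot,o)-\varphi$ is continuous and lies in $H^3$. It satisfies $v(o)=m(o)$ and $Pv=-\Xi$. Green's formula gives
$$m(o)=-\int(\varphi+v)\,\Xi\,dv_g=\langle v,Pv\rangle-\int P_{\hat g}1\,dv_{\hat g}.\tag{8.1}$$

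For a scalar-flat lcf metric, the formula in [CH] reduces to
$$P_{\hat g}1=c_n\operatorname{tr}\mathsf A^3+c_n'\Delta|\mathsf A|^2,\qquad c_n>0.$$
The tensor $\mathsf A$ is trace-free and Codazzi, and the Weyl tensor vanishes. Commuting derivatives gives
$$\nabla^a\nabla_a\mathsf A=n\mathsf A^2-|\mathsf A|^2\hat g.$$
Therefore $n\int\operatorname{tr}\mathsf A^3=-\int|\nabla\mathsf A|^2$. All boundary terms vanish by the decay of $\mathsf A$. Thus (8.1) becomes
$$m(o)=\langle v,Pv\rangle+\frac{c_n}n\int|\nabla\mathsf A|^2\,dv_{\hat g}\ge0.$$

If $m(o)=0$, then $\mathsf A$ is parallel and decays, so it vanishes. The metric $\hat g$ is then flat, complete and asymptotically Euclidean, hence isometric to $\mathbb R^n$. So $M$ is conformal to the round sphere. ∎
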